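\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Kug}{\mathcal{K}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
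\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\cD}{\check{D}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Locally homogeneous structures on K\"ahler manifolds]{Classification of Locally Homogeneous Holomorphic Structures on Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finite covering, the developing maps of all holomorphic locally homogeneous structures on compact K\"ahler and Fujiki manifolds. Once rational curves are dropped, every structure on a given manifold, whatever its model, is induced from exactly one member of an explicit finite-dimensional affine space of structures, modelled on a homogeneous vector bundle over a compact Hermitian symmetric space.
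\end{abstract}

\maketitle

\section{Introduction}

Biswas and McKay \cite{BM24} pose four classification problems about holomorphic Cartan geometries. For flat geometries, i.e., holomorphic $(X,G)$-structures, the problems are to find
\begin{itemize}
\item the compact manifolds which bear such a structure,
\item all of the structures on each of those manifolds,
\item the subvarieties which develop to the model,
\item the symmetries of each structure.
\end{itemize}
Our main subject is the second problem. We solve it, up to finite covering, on compact K\"ahler manifolds, and more generally on \emph{Fujiki manifolds}, i.e., compact complex manifolds bimeromorphic to K\"ahler ones. The proof also settles the first and third problems for those manifolds, and gives each structure a distinguished transitive algebra of local symmetries.

The answer involves the following models. Take a bounded symmetric domain $D$, with compact dual $\cD=L/P$, where $L$ is simply connected and $P$ has abelian nilradical $\fn$. Take an $L$-module $A$ with $\fn^2A=0$. The group $J:=L\ltimes A$ acts transitively on the vector bundle
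\[
Y:=L\times^P(A/\fn A)\longrightarrow\cD .
\]
A \emph{Kuga family} $M$ is a family of complex tori over a compact quotient $S=\Gamma\backslash D$, whose bundle $V$ of Lie algebras is a quotient of $Y|_D$, with periods lying in $A$. It bears some evident structures, its \emph{Kuga structures}, modelled on $(Y,J_M)$, where $J_M$ is generated by $J$ and the unitary part of the monodromy. A disc factor of $D$ is \emph{idle} if the corresponding factor of $L$ acts trivially on $A$. Section~\ref{sec:kuga} has the precise definitions.

\begin{Theorem}\label{thm:main}
Suppose that
\begin{enumerate}
\item $M$ is a connected Fujiki manifold containing no rational curves,
\item $M$ bears a holomorphic locally homogeneous structure, with any model.
\end{enumerate}
Then some finite unramified covering of $M$ is a Kuga family. Moreover, on any Kuga family $M\to S=\Gamma\backslash D$, for any complex Lie group $G$ acting faithfully and transitively on a connected complex manifold $X$:
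\begin{itemize}
\item the Kuga structures form a nonempty finite-dimensional affine space $\Kug(M)$, with space of translations
\[
\ker\bigl(H^1(\Gamma,A)\to H^1(S,V)\bigr)\ \oplus\bigoplus_{D_i\ \mathrm{idle}}H^0(D_i,2K_{D_i})^{\Gamma},
\]
\item the developing map of every $(X,G)$-structure on $M$ factors as
\[
\tM\xrightarrow{\ \dev_0\ }Y\xrightarrow{\ \iota\ }X,
\]
where $\dev_0$ is the developing map of a Kuga structure, and $\iota$ is a local biholomorphism, defined on all of $Y$, which pulls back the Lie algebra of $G$ to a $J$-invariant algebra of vector fields,
\item only one Kuga structure admits such a factorization,
\item if $G$ is a linear algebraic group acting algebraically, then $\iota$ is equivariant for a group morphism $J_M\to G$, and composition gives a bijection
\[
\{(X,G)\text{-structures on }M\}\ \cong\ \Kug(M)\times\{\text{equivariant local biholomorphisms }Y\to X\}/G .
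\]
\end{itemize}
\end{Theorem}

Both the base and the fibers of a Kuga family may be points. The second factor in the bijection is pure Lie theory: it asks for a morphism $J_M\to G$ and an open orbit covered by $Y$. The hypothesis on rational curves costs nothing. By \cite{BM16}, any Fujiki manifold with an $(X,G)$-structure is a bundle of flag varieties over one with no rational curves, and the structure is lifted from the base; see Section~\ref{subsec:rational}. In particular, every such Fujiki manifold is K\"ahler.

\begin{Example}
Suppose that $\Gamma$ is an irreducible lattice and that $D$ has rank at least two. Then $H^1(\Gamma,A)=0$ \cite[Chapter~IX, \S6]{Margulis}, and $\Gamma$ has dense image in the automorphism group of each disc factor, so $\Kug(M)$ is a point. Structures with linear algebraic model are then classified by the maps $\iota$ alone. If in addition $L$ fixes no nonzero vector of $A$, they all have injective developing maps; see Corollary~\ref{cor:uniformize}.
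\end{Example}

\begin{Example}
The Jahnke--Radloff manifolds \cite{JR15} are Kuga families over curves, with $A=\C^2\otimes\C^d$. Here $Y=\OO(1)^{\oplus d}$ is the complement of a codimension two linear subspace of $\PP^{d+1}$, so every local biholomorphism $Y\to\PP^{d+1}$ is a projective transformation. The flat projective structures on $M$ are therefore precisely its Kuga structures. The second derivative identifies sections of $V$ modulo periods with sections of $V\otimes K_S^2$. So if $S$ has genus $q$, these structures form an affine space of dimension $2d(q-1)$.
\end{Example}

\begin{Example}
Since $\iota$ is defined on all of $Y$, it immerses $\cD$ into $X$. So if $X$ contains no rational curves, every Fujiki manifold with an $(X,G)$-structure is covered by a torus. If moreover $G$ is linear algebraic, such a manifold exists only if a commutative subgroup of $G$ has an open orbit. For instance, let $X$ be the complement of a smooth conic in $\PP^2$, and let $G=\PP\!\operatorname{SL}_2$. Then no Fujiki surface has an $(X,G)$-structure. This settles \cite[Example~1.4]{BM24}. The ball quotients named at the end of that example do not occur, since their holonomy preserves no conic.
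\end{Example}

Earlier classifications treat particular models or particular manifolds. Kobayashi and Ochiai \cite{KO80} and Klingler \cite{Klingler98} dealt with affine and projective structures on surfaces. Jahnke and Radloff found the smooth projective varieties with flat projective or conformal structures \cite{JR15,JRquadric}; the appearance of Kuga families in this subject is their discovery. Hermitian symmetric models on K\"ahler--Einstein manifolds were studied by Kobayashi and Ochiai \cite{KO81} and by McKay \cite{McKayKE}, who went on to parabolic models \cite{McKayParabolic}. Mok and Yeung \cite{MokYeung} and Klingler \cite{Klingler01} proved uniqueness of the $(\cD,L)$-structure on $\Gamma\backslash D$, for irreducible $D$ of dimension at least two. On tori, translation invariance was studied by Dumitrescu and McKay \cite{DM}, and proved for linear algebraic groups by Biswas and Dumitrescu \cite{BD}. For general algebraic models, Biswas and McKay \cite{BM24} fibered each smooth projective variety with such a structure, after finite covering, by flag varieties and abelian varieties, over an unidentified base with ample canonical bundle. They conjectured a Fujiki version, to which we return in Section~\ref{sec:develop}.

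Our proof relies on monodromy. It does not classify Cartan geometries which are not flat.

\section{The main ideas and techniques}

We forget the model, and remember only the Lie algebra $\fg$ of vector fields which it puts on the universal covering space of $M$. The plan is to build the Lie algebra of $J$ inside the normalizer of $\fg$.

The abelian part comes first. The general fiber of a Shafarevich map is covered by a torus. The periods of a family of tori can be read as vertical vector fields, and a degree count on each torus shows that they normalize $\fg$. Fields which normalize a transitive algebra extend everywhere. So the periods extend across the special fibers, and force those fibers to be tori too.

The semisimple part comes from the Zariski closure of the monodromy of $\fg$, whose derived algebra is realized by vector fields. The canonical bundle of $M$ lies in a flat bundle, and is pulled back from an ample bundle on the base. We compare the two resulting metrics at a point where their ratio is largest. This shows that our vector fields project to a semisimple algebra with an open orbit on the base. A slope inequality then makes that algebra transitive, and the base locally symmetric. Hodge theory determines the action on the periods.

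Having found the algebra of $J$, we transplant $\fg$ to an open subset of $Y$. It spreads over all of $Y$ by homogeneity, and its developing map is $\iota$.

\section{Summary of the paper}

Sections~\ref{sec:structures} and~\ref{sec:kahler} collect the background, including the theorems which we quote. Sections~\ref{sec:tori} and~\ref{sec:kuga} define Kuga families and compute $\Kug(M)$. Section~\ref{sec:periods} shows that periods are symmetries, and Section~\ref{sec:shaf} uses this to fiber $M$ by tori. Sections~\ref{sec:monodromy}, \ref{sec:base} and~\ref{sec:fibers} construct the Kuga structure attached to $\fg$. Section~\ref{sec:factor} finishes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:develop} finds the subvarieties which develop.

\section{Review of locally homogeneous structures}\label{sec:structures}

\subsection{Definition}
Manifolds are connected, and vector fields are holomorphic. Write $\tM$ for the universal covering space of $M$, and $\Pi:=\pi_1(M)$. An \emph{$(X,G)$-structure} is a local biholomorphism $\dev\colon\tM\to X$, equivariant for a \emph{holonomy} morphism $\rho\colon\Pi\to G$, taken up to the action of $G$. We call the model \emph{algebraic} if $G$ is a linear algebraic group acting faithfully and algebraically.

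A \emph{transitive algebra} on $M$ is a $\Pi$-invariant finite-dimensional Lie algebra of vector fields on $\tM$ which spans every tangent space. For example, $\dev$ pulls back the Lie algebra of $G$ to a transitive algebra $\fg$. Boldface letters denote the flat vector bundles associated to $\Pi$-modules, so evaluation is a surjection $\bm{\fg}\to TM$.

\subsection{Analytic continuation}
The next lemma is a form of the classical extension principle for Killing fields.

\begin{Lemma}\label{lem:extend}
Take a transitive algebra $\fk$ on $M$, and a connected open set $\Omega\subseteq\tM$.
\begin{enumerate}
\item The vector fields on $\Omega$ which normalize $\fk$ extend to $\tM$, and form a finite-dimensional Lie algebra $\widehat{\fk}$.
\item Every finite-dimensional space $E$ of vector fields on $\Omega$ with $[\fk,E]\subseteq E$ extends to $\tM$.
\item If $\fm$ is the Lie algebra of the Zariski closure of the image of $\Pi$ in $\Aut\fk$, then every derivation in $[\fm,\fm]$ is induced by an element of $\widehat{\fk}$.
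\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), consider the sheaf of pairs $(\xi,a)$ of a local vector field $\xi$ and a constant $a\in\End\fk$ with $[\xi,\eta]=a(\eta)$ for all $\eta\in\fk$. For (2), consider the sheaf of $\fk$-equivariant linear maps from $E$ to local vector fields. In each case the equations prescribe all first derivatives, so a solution is determined by its value at a point. The local flows of $\fk$, together with their linear actions on $\fk$ and $E$, carry solutions to solutions. So all stalks have the same finite dimension. Both sheaves are thus locally constant, and so constant on $\tM$.

For (3), let $\fk_x$ be the isotropy algebra of a point. An automorphism of the pair $(\fk,\fk_x)$ acts on the germ of $\tM$ at $x$, which is a local coset space. By (1), every derivation of that pair comes from $\widehat\fk$. All isotropy algebras are conjugate under inner automorphisms. So $\Pi$ acts through the product of the inner automorphism group with the algebraic group $\Aut(\fk,\fk_x)$. Hence a finite index subgroup of $\Pi$ acts through a connected Lie group, whose Lie algebra $\mathfrak b$ comes from $\widehat\fk$. By Chevalley's theorem, the algebraic hull of $\mathfrak b$ has derived algebra $[\mathfrak b,\mathfrak b]$, so $[\fm,\fm]\subseteq\mathfrak b$.
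\end{proof}

\subsection{Rational curves}\label{subsec:rational}
Take a Fujiki manifold $M$ with a $(G/H,G)$-structure. By \cite[Theorem~2]{BM16}, there is a holomorphic fiber bundle $M\to M'$, with fiber a flag variety $H'/H$, over a Fujiki manifold $M'$ containing no rational curves, so that the structure is the lift of a $(G/H',G)$-structure on $M'$. This means that $\tM=\tM'\times_{G/H'}G/H$, with the same holonomy. Theorem~\ref{thm:main} applies to $M'$ and to the group of transformations of $G/H'$ induced by $G$.

\section{Review of K\"ahler geometry}\label{sec:kahler}

This section states the general theorems used below.

\subsection{Nef bundles}\label{subsec:nef}
On a compact complex manifold, quotients and extensions of nef vector bundles are nef, and so is the kernel of a surjection from a nef bundle to a trivial one \cite[Proposition~1.15]{DPS}. On a Fujiki manifold, flat line bundles are nef, by the $\partial\bar\partial$-lemma. A Fujiki manifold with nef tangent bundle is K\"ahler \cite{Demailly}, and has a finite unramified covering which fibers smoothly over a torus with Fano fibers \cite[Main Theorem]{DPS}. If it contains no rational curves, it is therefore covered by a torus.

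\subsection{The Shafarevich morphism}\label{subsec:shaf}
Take a representation of the fundamental group of a compact K\"ahler manifold, with torsion free and Zariski dense image in a semisimple group. There is a holomorphic map with connected fibers onto a normal projective variety of general type, which contracts a connected compact analytic subset just when the representation has finite image on it \cite[Th\'eor\`eme~1]{CCE}. This builds on work of Koll\'ar, Campana and Zuo. The same holds on a Fujiki manifold, since the map defined on a K\"ahler modification contracts the fibers of the modification.

\subsection{Ample canonical bundles}\label{subsec:ample}
A Moishezon manifold with no rational curves is projective \cite{VP}. If it has general type, its canonical bundle is ample, by the cone and base point free theorems and \cite{Kawamata}. A compact manifold with ample canonical bundle has a K\"ahler--Einstein metric, by Aubin and Yau. Its tensor bundles are then Hermite--Einstein, hence semistable, and holomorphic maps between tensor bundles of equal slope are parallel \cite{Kobayashi}.

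\subsection{Harmonic metrics}\label{subsec:harmonic}
A flat bundle on a compact K\"ahler manifold, whose monodromy has reductive Zariski closure, has a harmonic metric: an equivariant harmonic map to the symmetric space of that closure, sitting totally geodesically in the space of Hermitian metrics \cite{Corlette}. The restriction of this map to any holomorphic arc is harmonic \cite{Sampson}.

\subsection{Hodge structures}\label{subsec:hodge}
For a polarized complex variation of Hodge structure on a compact K\"ahler manifold, the Zariski closure of the monodromy is reductive. Its Lie algebra is normalized by the operator which grades the Hodge decomposition at any point. Both facts follow from the theorem of the fixed part \cite{Deligne}.

\section{Torus fibrations}\label{sec:tori}

Here we show that a K\"ahler family of tori is flat. The averaging argument goes back to Blanchard \cite{Blanchard}. We state it so that it also applies before we know that we have a fibration.

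\begin{Lemma}\label{lem:average}
Take a compact complex manifold $M$ with a closed real $(1,1)$-form $\omega_0$. Suppose that a real torus $\TT=\Lambda_\R/\Lambda$ acts by biholomorphisms on a Galois covering space $M^\sharp$ of $M$, normalized by the deck group. Suppose that the orbits through a dense set of points are free, and are complex submanifolds on which $\omega_0$ is cohomologous to a K\"ahler form. Then:
\begin{enumerate}
\item all stabilizers are finite, and the orbits form a holomorphic foliation,
\item some closed real $(1,1)$-form on $M$ is positive on the leaves,
\item there is a submersion $p\colon\tM\to\Lambda_\R$ with complex level sets, and a cocycle $c\colon\Pi\to\Lambda_\R$, with
\[
p(x+\lambda)=p(x)+\lambda,\qquad p(\gamma x)=\gamma p(x)+c(\gamma)\qquad(\lambda\in\Lambda_\R,\ \gamma\in\Pi).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\omega$ be the average of $\omega_0$ over $\TT$; it descends to $M$. By the Cartan formula, $\omega(\cdot,\lambda)$ is closed and $Q(\lambda,\lambda'):=\omega(\lambda,\lambda')$ is constant, for $\lambda,\lambda'\in\Lambda_\R$. On the orbits in our dense set, $\omega$ is positive, so $Q$ is nondegenerate. Hence no nonzero $\lambda$ vanishes anywhere. By continuity, every orbit has complex tangent spaces, on which $\omega$ is positive. Define $p$ by $Q(dp(\xi),\lambda)=\omega(\xi,\lambda)$. The form $dp$ is $\Pi$-equivariant and is the identity on $\Lambda_\R$. Its kernel is the $\omega$-orthogonal complement of a complex subspace, so is complex.
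\end{proof}

A \emph{torus fibration} $f\colon M\to S$ is a proper holomorphic submersion whose fibers are complex tori. Let $V\to S$ be the bundle of their Lie algebras, and $\Lambda\subset V$ the local system of lattices. Local sections of $V$ are vertical vector fields on $M$, the \emph{translation fields}. The \emph{period fields} are the complex linear combinations of sections of $\Lambda$. They form a vector space
\[
A\subseteq H^0(\tS,V),\qquad\text{with subspaces}\quad F_s:=\ker(A\to V_s),\quad s\in\tS .
\]

Suppose that $M$ is compact and K\"ahler. Lemma~\ref{lem:average} applies to $M^\sharp=M\times_S\tS$. So $\Lambda$ injects into $\Pi$, and $\tM\to\tS$ is an affine bundle modelled on $V$. The level set $p=0$ is a holomorphic section $\varphi_0$ with
\begin{equation}\label{eq:flat}
\gamma\varphi_0-\varphi_0\in A\qquad\text{for all }\gamma\in\Pi .
\end{equation}
The form $Q$ gives a flat Hermitian form on $\Lambda\otimes\C$, positive on the kernel of $\Lambda\otimes\C\to V_s$ and negative on its orthogonal complement. Identify $A$ with the orthogonal complement of the kernel of $\Lambda\otimes\C\to A$. Then $A$ has a $\Pi$-invariant Hermitian form, positive on $F_s$ and negative on $F_s^\perp$, so $A$ is a polarized complex variation of Hodge structure. By Griffiths' curvature formula, $\det V^*$ is semipositive. Hence if $K_S$ is ample, then
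\begin{equation}\label{eq:canonical}
K_M=f^*(K_S\otimes\det V^*)\quad\text{is pulled back from an ample line bundle on }S .
\end{equation}

\section{Kuga families and their models}\label{sec:kuga}

\subsection{The models}
For background, see \cite{Satake}. Split a bounded symmetric domain into irreducible factors, $D=\prod D_i$, and place it inside its compact dual $\cD=\prod\cD_i$ by the Borel embedding. Let $L=\prod L_i$ be the universal covering group of $\Aut(\cD)^0$, with Lie algebra $\fl=\bigoplus\fl_i$. Let $L_\R\subseteq L$ be the connected subgroup covering $\Aut(D)^0$. Each point $s\in\cD$ has an isotropy algebra $\fp_s$, with abelian nilradical $\fn_s$. A \emph{grading element} at $s$ is an $e\in\fl$ for which $\ad e$ is semisimple, with eigenvalue $1$ on $\fn_s$, $0$ on $\fp_s/\fn_s$, and $-1$ on $\fl/\fp_s$.

A finite-dimensional $L$-module $A$ is \emph{short} if $\fn_s^2A=0$. Equivalently, $e$ has just two eigenvalues on each nontrivial irreducible summand $W$. Then only one factor of $L$ acts on $W$, the top eigenspace is $\fn_sW$, and the eigenvalue on $W/\fn_sW$ is negative. Split $A=A_0\oplus A_+$ into its trivial and nontrivial parts. Let $\VV\to\cD$ be the vector bundle with fibers $A/\fn_sA$, and let $Y$ be its total space, a simply connected manifold. By the Borel--Weil theorem, $H^0(\cD,\VV)=A$. The group $J=L\ltimes A$ acts transitively on $Y$, and so its Lie algebra is a transitive algebra on $Y$. The group $\Aut_L(A)$ acts on $Y$ as well.

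\begin{Lemma}\label{lem:BW}
Every finite-dimensional $\fl$-invariant space of sections of $\VV$ over a connected open subset of $\cD$ lies in $A$.
\end{Lemma}

\begin{proof}
Read the sections as vertical vector fields commuting with $A$. By Lemma~\ref{lem:extend}(2), they extend to $Y$. The extensions are still vertical and commute with $A$, so they are global sections of $\VV$.
\end{proof}

\subsection{The families}
A \emph{Kuga family} is a torus fibration of a compact K\"ahler manifold $M$ over $S=\Gamma\backslash D$, with $\Gamma\subset\Aut(D)^0$ torsion free, whose space $A$ of period fields has a structure of short $L$-module so that
\begin{enumerate}
\item[(K1)] $F_s=\fn_sA$ for all $s\in D$, i.e., $V$ pulls back to $\VV|_D$,
\item[(K2)] each $\gamma\in\Gamma$ acts on $A$ as $\ell u$, where $\ell\in L_\R$ lifts $\gamma$ and $u$ lies in a fixed compact subgroup of $\Aut_L(A)$.
\end{enumerate}
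These include Kuga's families of abelian varieties \cite[Chapter~IV]{Satake}, but we ask neither for a section nor for projectivity. The module structure is unique. Indeed, by the Borel density theorem and (K2), the image of $\fl$ in $\End A$ is the sum of those simple ideals, in the Lie algebra of the Zariski closure of the monodromy, on which $\Gamma$ acts unboundedly. Each such ideal is $\Gamma$-equivariantly isomorphic to just one $\fl_i$, in just one way.

Let $J_M$ be the group of transformations of $Y$ generated by $J$ and the elements $u$ of (K2).

\subsection{The structures}
A \emph{Kuga structure} is given by two pieces of data:
\begin{itemize}
\item a map $\delta=\prod\delta_i\colon D\to\cD$, where $\delta_i$ is the Borel embedding unless $D_i$ is an idle disc, in which case $\delta_i\colon D_i\to\PP^1$ is any immersion with $\Gamma$-invariant Schwarzian derivative, taken up to M\"obius transformation,
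\item a holomorphic section $\varphi$ of $\tM\to D$ with $\gamma\varphi-\varphi\in A$ for all $\gamma\in\Pi$, taken up to adding elements of $A$.
\end{itemize}
Since $\VV$ is pulled back from the factors which are not idle, $\delta^*\VV=\VV|_D$. The developing map is
\[
\dev_0\colon\tM\to Y,\qquad\varphi(s)+v\longmapsto v\in\VV_{\delta(s)} .
\]
It is equivariant for a morphism $\rho_0\colon\Pi\to J_M$, whose image together with $J$ generates $J_M$.

\begin{Proposition}\label{prop:moduli}
The Kuga structures form the affine space described in Theorem~\ref{thm:main}.
\end{Proposition}

\begin{proof}
The choices of $\delta$ are parameterized by their Schwarzian derivatives. By \eqref{eq:flat}, there is at least one choice of $\varphi$. Any two differ by an Eichler integral, i.e., by a $\Gamma$-invariant element of $H^0(D,V)/A$. These are the global sections on $S$ of the quotient of the sheaf $V$ by the local system $A$. By the long exact sequence, it remains to see that $H^0(S,V)=A^\Gamma$. By (K2), $V$ is the sum of the unitary flat bundle $\bm{A}_0$, whose holomorphic sections are flat, and of bundles modelled on multiples of the irreducible isotropy modules $W/\fn W$. The latter are Hermite--Einstein. They have negative slope, because $e$ has a negative eigenvalue on $W/\fn W$, as it does on the tangent space. So they have no nonzero sections.
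\end{proof}

\section{Period fields are symmetries}\label{sec:periods}

This section proves two relative versions of translation invariance on tori; compare \cite{BD,DM}.

\begin{Lemma}\label{lem:periods}
Take a torus fibration $M\to S$, with $S$ perhaps not compact. The period fields normalize every transitive algebra $\fg$ on $M$.
\end{Lemma}

\begin{proof}
We can assume that $S$ is a ball, so that the real torus $\TT=\Lambda_\R/\Lambda$ acts on $M$ by biholomorphisms. By homogeneity, there is a $k$ for which elements of $\fg$ are determined by their $(k-1)$-jets at any point. So $\bm\fg$ is a subbundle of the jet bundle $J^kTM$.

Take a fiber $Z$. The bundle $TM|_Z$ is an extension of trivial bundles on whose sections $\TT$ acts trivially. So every exterior power of $J^kTM|_Z$ has a $\TT$-invariant filtration with quotients of that kind. Therefore $\TT$ acts unipotently on its holomorphic sections, and so trivially, since $\TT$ is compact. The flat line bundle $\det\bm\fg|_Z$ lies in such an exterior power. It maps nontrivially to a trivial bundle, so it is trivial. It is thus spanned by a holomorphic section, which $\TT$ fixes. Hence the subbundle $\bm\fg\subseteq J^kTM$ is $\TT$-invariant.

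This subbundle determines $\fg$. Indeed, take a basis $\xi_a$ of $\fg$ and a local vector field $\xi$ with $j^k\xi=\sum c_a\,j^k\xi_a$. Differentiating gives $\sum dc_a\otimes j^{k-1}\xi_a=0$, so the $c_a$ are constant. So $\TT$ preserves the sheaf $\fg$, and its generators normalize $\fg$.
\end{proof}

\begin{Lemma}\label{lem:algebraic}
Take a torus fibration of a compact K\"ahler manifold $M$, and an $(X,G)$-structure on $M$ with algebraic model. Let $C\subseteq G$ be the Zariski closure of $\rho(\Lambda)$. Then each fiber of $\tM\to\tS$ develops into a single $C^0$-orbit, and $A\subseteq\fg$.
\end{Lemma}

\begin{proof}
Write $X=G/H$, and let $N$ be the normalizer of $H^0$. The map $X\to G/N$ is affine, as its fiber is a finite quotient of the linear algebraic group $N/H^0$. Under the Pl\"ucker embedding of $G/N$ as a set of isotropy algebras, $\OO(1)$ pulls back to $-K_X$, up to a character of $G$. So $-K_X$ is an ample line bundle on the quasiprojective variety $X$.

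Let $B\subseteq X$ be the Zariski closure of the image of a fiber $\tM_s$. It is irreducible and $C$-invariant. Take a closed $C$-invariant proper subvariety $B'\subset B$. For some $k$, there are nonzero regular sections of $-kK_X|_B$ vanishing on $B'$. The commutative group $C$ has an eigenvector among them. This pulls back to a nonzero holomorphic section of a flat line bundle on the torus $\tM_s/\Lambda$, which can have no zeros. So $\dev(\tM_s)$ misses $B'$. Hence each of its points has a dense $C$-orbit in $B$, and they all lie in one orbit $C^0/C_s$.

The map $\tM_s\to C^0/C_s$ has $\Lambda$-periodic, hence constant, logarithmic derivative. Take $\lambda\in\Lambda$ with $\rho(\lambda)\in C^0$. Along $\tM_s$, the field $\lambda$ agrees with some $a$ in the Lie algebra of $C$, and $\exp(a)\rho(\lambda)^{-1}\in C_s$. Since $C_s$ has finitely many components, we can correct $a$ by an element of the Lie algebra of $C_s$ so that $\exp(ka)=\rho(\lambda)^k$ for some integer $k\ge1$. Only countably many $a$ satisfy such an equation. So countably many of the analytic sets $\{\lambda=a\}$ cover $\tM$, and one of them is $\tM$. Hence $\lambda\in\fg$. Such elements $\lambda$ have finite index in $\Lambda$, so they span $A$.
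\end{proof}

\section{Applying the Shafarevich fibration}\label{sec:shaf}

We now fiber $M$ by tori. For projective varieties with algebraic models, this step is in \cite{BM24}, by a different argument.

\begin{Proposition}\label{prop:fibration}
Take a Fujiki manifold $M$ containing no rational curves, with a transitive algebra $\fg$. After replacing $M$ by a finite unramified covering, $M$ is K\"ahler and has a torus fibration over a projective manifold $S$ with ample canonical bundle.
\end{Proposition}

\begin{proof}
\emph{The general fiber.} By Selberg's lemma, we can assume that the Zariski closure of the image of $\Pi$ in $\GL(\fg)$ is connected, and that $\Pi$ has torsion free image in the quotient of that closure by its radical. Let $f_0\colon M\to S_0$ be the associated Shafarevich morphism. Let $M^\circ$ be the preimage of a dense Zariski open set over which $f_0$ is a submersion, and take a fiber $Z\subseteq M^\circ$. The monodromy along $Z$ lies in the radical, so $\bm\fg|_Z$ is an iterated extension of flat line bundles. Hence $TM|_Z$ is nef. The normal bundle of $Z$ is trivial, so $TZ$ is nef, and $Z$ is covered by a torus, by Section~\ref{subsec:nef}.

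\emph{Extending the periods.} Locally on the base of $M^\circ$, the translation subgroup of $\pi_1(Z)$ defines a finite covering which is a torus fibration. Its lattices give a local system of commuting vector fields on $M^\circ$. By Lemmas~\ref{lem:periods} and~\ref{lem:extend}(1), these extend to $\tM$. Since $\pi_1(M^\circ)\to\Pi$ is onto, they form a $\Pi$-invariant subgroup $\Lambda\subset\widehat\fg$. A further finite covering replaces $\Lambda$ by a finite index subgroup, and arranges that $\Pi$ has torsion free image in $\GL(\Lambda)$. Now $\pi_1(Z)$ acts trivially on $\Lambda$, so $Z$ is a torus with lattice $\Lambda$. Let $M^\sharp\to M$ be the covering defined by the kernel of $\Pi\to\GL(\Lambda)$. The tori $Z$ lift to $M^\sharp$.

Pull back a Hermitian metric from $M$ to $M^\sharp$. The general fibers $Z$ have bounded volume, by comparison with a K\"ahler form on a modification of $M$. By Lelong's lower bound for the volume of an analytic set in a ball, their lifts have bounded diameter. So for a dense set of initial points, the trajectories of $\Lambda_\R$ stay within a fixed distance of the initial point. By continuity all trajectories do, so they are complete. Thus $\TT=\Lambda_\R/\Lambda$ acts on $M^\sharp$.

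Push the K\"ahler form of the modification down to $M$, and let $\omega_0$ be a smooth $(1,1)$-form in its class. On a general fiber, that class contains a K\"ahler current, whose average over translations is a K\"ahler form. So Lemma~\ref{lem:average} applies.

\emph{Removing multiple fibers.} Suppose that $\gamma x=x+\lambda$ with $\gamma\in\Pi$, $x\in\tM$, $\lambda\in\Lambda_\R$. Then $\gamma$ preserves a compact orbit in $M^\sharp$, so acts on $M^\sharp$ with finite order, hence trivially. Therefore $\lambda\in\Lambda\otimes\Q$ and $c(\gamma)=\lambda$. Apply a $\Q$-linear retraction $\R\to\Q$ to $c$, to get a cocycle $c'$ with values in $\Lambda\otimes\Q$. It has bounded denominators, as $\Pi$ is finitely generated. So $\{\gamma\mid c'(\gamma)\in\Lambda\}$ is a finite index subgroup of $\Pi$, containing the translations by $\Lambda$. Pass to the associated covering. Now $\gamma x=x+\lambda$ only when $\lambda\in\Lambda$ and $\gamma$ is translation by $\lambda$. The leaves in $M$ are therefore tori with trivial holonomy, and form a torus fibration $f\colon M\to S$.

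\emph{The base.} The map $f_0$ factors through a generically finite map $S\to S_0$, so $S$ is Moishezon and of general type. A rational curve in $S$ would lift to $\tS$, and then to the level set $p=0$ in $\tM$, so there is none. By Section~\ref{subsec:ample}, $K_S$ is ample. The form of Lemma~\ref{lem:average}(2) becomes K\"ahler when we add a large multiple of a K\"ahler form from $S$.
\end{proof}

\section{Symmetries from monodromy}\label{sec:monodromy}

From here to the end of Section~\ref{sec:fibers}, $f\colon M\to S$ is a torus fibration of a compact K\"ahler manifold, $K_S$ is ample, and $\fg$ is a transitive algebra on $M$. We speak of the \emph{algebraic case} when $\fg$ comes from a structure with algebraic model.

By Lemma~\ref{lem:periods}, $\fk:=\fg+A$ is a transitive algebra. Let $\fm$ be the Lie algebra of the Zariski closure of the image of $\Pi$ in $\Aut\fk$. It preserves both $\fg$ and $A$. Let
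\[
\fe:=\bigl\{\xi\in\widehat\fk\ \big|\ \ad\xi|_\fk\in[\fm,\fm]+\ad A\bigr\}.
\]
In the algebraic case, $\fk=\fg$ by Lemma~\ref{lem:algebraic}, and $\fm\subseteq\ad\fg$ because $\Ad G$ is algebraic; in that case we replace $\fe$ by $\fe\cap\fg$. In either case, $\fe$ is a $\Pi$-invariant Lie algebra which contains $A$ and normalizes $\fg$ and $A$. By Lemma~\ref{lem:extend}(3), it maps onto $[\fm,\fm]+\ad A$. Since $A$ spans the vertical tangent spaces, $\fe$ projects to a $\Pi$-invariant Lie algebra $\fs$ of vector fields on $\tS$.

The proof of the next result refines the familiar fact that a harmonic metric gives flat sections plurisubharmonic log norm.

\begin{Proposition}\label{prop:semisimple}
The algebra $\fs$ is semisimple, and spans some tangent space of $\tS$.
\end{Proposition}

\begin{proof}
A finite covering changes neither $\fm$ nor $\fe$, so we can assume that the Zariski closure is connected. Let $n:=\dim M$. The transpose of evaluation embeds $K_M$ in $\bigwedge^n\bm\fk^*$. Take a composition series of $\bigwedge^n\fk^*$ as a module over $\fm+\ad A$, and take its smallest term whose bundle contains $K_M$. Projecting to the top quotient $W$ of that term gives a nonzero map $K_M\to\bm W$. Off its zeros, we get a holomorphic map $\sigma$ from $\tM$ to $\PP W$, equivariant under $\fe$.

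The abelian ideal $\ad A$ acts on the irreducible module $W$ by scalars. So $W$ is irreducible under $\fm$, and thus under $\Pi$. The algebras $\fe$ and $\fm$ have the same image in $\mathfrak{pgl}(W)$, and that image is semisimple. Also, $d\sigma$ kills vertical vectors.

Give $\bm W$ a harmonic metric $h$. By \eqref{eq:canonical}, $K_M$ has a metric whose curvature is positive on every vector which is not vertical. Let $x$ be a point where the norm of $K_M\to\bm W$ is largest. Let $I\subseteq T_{\sigma(x)}\PP W$ be the subspace spanned by $\fm$, so $I=d\sigma(\fe(x))$. We claim that
\begin{equation}\label{eq:claim}
\text{if }\xi\in T_x\tM\text{ and }d\sigma(\xi)\perp I,\text{ then }\xi\text{ is vertical.}
\end{equation}
Take a holomorphic arc tangent to $\xi$, with parameter $t$. Choose a frame of $K_M$ along it whose image in $W$ is $v=v_0+tv_1+O(t^2)$, with $|v_0|=1$ and $v_1\perp v_0$ in the metric $h(x)$. By hypothesis, $v_1\perp\fm v_0$. In normal coordinates, $h=\exp(u)$, where $u=ta+\bar ta^*+O(|t|^2)$, with $a$ and $a^*$ in the image of $\fm$. As $h$ is harmonic on the arc, $u$ has no $|t|^2$ term. Expanding $|v|_h^2=\langle\exp(u)v,v\rangle$, we find at $t=0$ that
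\[
\partial_t\partial_{\bar t}\log|v|^2_h=|v_1|^2+\tfrac12\bigl(|av_0|^2+|a^*v_0|^2\bigr)-|\langle av_0,v_0\rangle|^2\ \ge\ 0 .
\]
At a maximum of the norm of $K_M\to\bm W$, the sum of this quantity and the curvature of $K_M$ on $\xi$ is at most zero. This proves \eqref{eq:claim}.

Compose $d\sigma$ with orthogonal projection to $I$. The result maps $\fe(x)$ onto $I$, and has vertical kernel. So $\fs$ spans the tangent space of $\tS$ below $x$. By \eqref{eq:claim} again, the kernel of $d\sigma$ is exactly the vertical space, at $x$ and hence near $x$. So any element of $\fe$ acting trivially on $\PP W$ is vertical. Thus $\fs$ is a quotient of the semisimple image of $\fe$ in $\mathfrak{pgl}(W)$.
\end{proof}

\section{The base}\label{sec:base}

Next we identify $S$ and $\fs$. The passage from a Hermitian symmetric model to a locally symmetric metric is known \cite{KO81,McKayKE}. We include a short proof, because we need to keep track of the factors.

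\begin{Proposition}\label{prop:base}
The manifold $\tS$ is a bounded symmetric domain $D$, and $\fs=\delta^*\fl$ for a local biholomorphism $\delta=\prod\delta_i\colon D\to\cD$. If $\dim D_i\ge2$, we can take $\delta_i$ to be the Borel embedding.
\end{Proposition}

\begin{proof}
\emph{Transitivity.} Let $m:=\dim S$, and normalize degrees with respect to $K_S$ so that $T^*S$ has slope $1$. At a point, let $\fs^j$ consist of the fields vanishing to order at least $j+1$, so that $\fs^{-1}=\fs$. If $\xi\in\fs^i$ and $\eta\in\fs^j$ with $i+j\ge1$, then $\ad\xi\,\ad\eta$ raises the filtration, so it has trace zero. The Killing form $\kappa$ is nondegenerate, so $\fs^2=0$ and $\fs^1\subseteq(\fs^0)^\perp$.

Let $\bm\fs^j$ be the kernel of the sheaf map $\bm\fs\to J^jTS$. We have injections
\[
\bm\fs/\bm\fs^0\hookrightarrow TS,\qquad\bm\fs^0/\bm\fs^1\hookrightarrow\End TS,\qquad\bm\fs^1\hookrightarrow\operatorname{Sym}^2T^*S\otimes TS
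\]
into semistable bundles of slopes $-1$, $0$, $1$. The first sheaf has rank $m$, and the last has rank at most $m$. Hence
\[
0=\deg\bm\fs\le-m+\rank\bm\fs^1\le0 .
\]
So $\bm\fs^1=(\bm\fs^0)^\perp$. The transpose of evaluation, $T^*S\to\bm\fs^*\cong\bm\fs$, therefore takes values in $\bm\fs^1$. The resulting map $T^*S\to\operatorname{Sym}^2T^*S\otimes TS$ is generically injective. It is parallel for the K\"ahler--Einstein metric, so it is injective at every point. Thus $\fs$ is transitive, and $\bm\fs^1\cong T^*S$ is a parallel subbundle.

At each point, the isotropy algebra $\fs^0$ has orthogonal complement $\fs^1$, an abelian algebra of nilpotent elements. So $\fs^0$ is parabolic \cite[Chapter~VIII, \S10]{Bourbaki}, with abelian nilradical. It contains no nonzero ideal of $\fs$. Sending a point to its isotropy algebra is a local biholomorphism $\delta$ from $\tS$ to a compact Hermitian symmetric space with automorphism algebra $\fs$.

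\emph{Symmetry.} Each big cell of that space is an affine space, so has a flat torsion free connection. The big cells through a point are permuted transitively by $\exp\fs^1$. So any two of these connections differ by a section of $\bm\fs^1$, and the Atiyah class of $TS$ lies in $H^1(S,\bm\fs^1)$. View the K\"ahler--Einstein curvature $R$ as a $(0,1)$-form valued in $\operatorname{Sym}^2T^*S\otimes TS$. By the Bianchi identity, it is the harmonic representative of the Atiyah class. As $\bm\fs^1$ is parallel, $R$ takes values in it:
\[
R(\xi,\bar\eta)=[\beta(\bar\eta),\xi]\in\fs^0/\fs^1\subseteq\End TS,
\]
for a $(0,1)$-form $\beta$ valued in $\bm\fs^1\cong T^*S$. If $e$ is a grading element and $\nu\in\fs^1$, the trace of $[\nu,\xi]$ on the tangent space is $-\frac12\kappa(e,[\nu,\xi])=-\frac12\kappa(\nu,\xi)$. So $\beta$ is a constant multiple of the Ricci form, and $R$ is parallel. Hence $\tS$ is a bounded symmetric domain $D$.

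The formula for $R$ shows that the complexified holonomy algebra is $\fs^0/\fs^1$. It also identifies $\fl$ with $\fs/\fs^0\oplus\fs^0/\fs^1\oplus\fs^1\cong\fs$, by an isomorphism which is the identity on the tangent space. So $\delta$ maps $D$ to $\cD$ and preserves the subbundle $\fp/\fn$ of the endomorphisms of the tangent bundle. It then preserves the irreducible summands of the tangent bundle, so $\delta=\prod\delta_i$.

\emph{Rigidity.} If $D_i$ has rank at least two, $\fl_i$ is the whole algebra of local infinitesimal automorphisms of this first order structure \cite{Ochiai}, so $\delta_i^*\fl_i=\fl_i$. Suppose that $D_i$ is a ball of dimension at least two. The Schwarzian tensor of $\delta_i$ is invariant under the projection to $\Aut(D_i)$ of a finite index subgroup of $\pi_1(S)$. By the Borel density theorem, that projection is dense or is a cocompact lattice. If it is dense, the tensor is invariant under the geodesic symmetries, and so vanishes, having odd order. If it is a lattice, the tensor vanishes because a compact ball quotient of dimension at least two has only one flat projective structure \cite{MokYeung,Klingler01}.
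\end{proof}

\section{The fibers}\label{sec:fibers}

Write $S=\Gamma\backslash D$. In this section we assume that $\Gamma\subset\Aut(D)^0$, which a finite covering arranges. Let $T_i\subseteq TS$ be the summand tangent to $D_i$, and identify $\fs$ with $\fl$ by $\delta$.

Let $\fd$ be the image of $\fe$ in $\End A$. It is the derived algebra of the Lie algebra of the Zariski closure of the monodromy of $A$, so it is semisimple by Section~\ref{subsec:hodge}. The kernel $\ft$ of $\fe\to\fl\oplus\fd$ consists of vertical fields commuting with $A$, i.e., of translation fields. The quotient $\fe/\ft$ maps onto both summands, so is semisimple. Let $\fj\supseteq\ft$ be the unique ideal of $\fe$ for which $\fj/\ft\to\fl$ is an isomorphism. It is $\Pi$-invariant. Through it, $\fl$ acts on $A$, with image an ideal of $\fd$.

\begin{Proposition}\label{prop:kuga}
With this action on $A$, the fibration $M\to S$ is a Kuga family. We can take $\delta_i$ to be the Borel embedding unless $D_i$ is an idle disc.
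\end{Proposition}

\begin{proof}
The subspace $F_s$ consists of the period fields vanishing on the fiber $\tM_s$. So the flows of $\fj$ permute these subspaces, and $\fp_{\delta(s)}$ preserves $F_s$. Let $\epsilon$ be the projection of $A$ onto $F_s$ along $F_s^\perp$. It normalizes $\fd$, by Section~\ref{subsec:hodge}. So
\[
\epsilon=\epsilon'+\sum e_i,\qquad e_i\in\fl_i,\quad[\epsilon',\fl]=0,
\]
summing over the factors $\fl_i$ which act nontrivially on $A$. The operator $\ad e_i$ is semisimple, with eigenvalues among $-1,0,1$. Its nonnegative part is the stabilizer of $F_s$ in $\fl_i$, which contains the maximal parabolic subalgebra $\fp_{\delta(s)}\cap\fl_i$. Hence $e_i$ is zero or is a grading element of $\fl_i$ at $\delta(s)$.

Let $\xi^\dagger$ denote the adjoint for the flat Hermitian form on $A$. The conjugation $\theta\xi:=-\xi^\dagger$ commutes with $\Pi$ and preserves $\fd$. Let $w:=\exp(\pi\sqrt{-1}\,\epsilon)$. Then $w\xi^\dagger w^{-1}$ is the adjoint of $\xi$ for a definite form, so $\tr(\xi w\xi^\dagger w^{-1})>0$ for $\xi\ne0$. Distinct simple ideals of $\fd$ are orthogonal for the trace form, and $w$ normalizes each of them. So $\theta$ preserves each of them.

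The flat bundle $\bm\fl_i$ is not unitary, since its quotient $T_i$ has negative degree. If $e_i=0$, then $\tr(\xi\xi^\dagger)$ would be a flat positive definite form on it. So $e_i$ is a grading element.

The operator $\epsilon$ preserves the $\fl$-isotypic components of $A$, and has at most two eigenvalues. So on a component of nontrivial type $W$, the operator $\sum e_i$ has just two eigenvalues and $\epsilon'$ is a scalar. Hence $A$ is short, and $F_s\cap A_+=\fn_{\delta(s)}A$. The subspace $F_s\cap A_0$ does not depend on $s$, as $\fl$ acts trivially on $A_0$. Its elements vanish identically, so it is zero. Thus $F_s=\fn_{\delta(s)}A$.

Suppose that $D_i$ is a disc which is not idle. The real form of $\fl_i$ defined by $\theta$ is $\Gamma$-invariant, so it is not compact. The $\theta$-invariant Borel subalgebras therefore form a circle in $\PP^1$. Since $\theta e_i=-e_i$, the image of $\delta_i$ misses that circle, so lies in a round disc. The Poincar\'e metric of that disc pulls back to a $\Gamma$-invariant metric on $D_i$, which is complete because $\Gamma$ acts cocompactly. So $\delta_i$ is an isomorphism onto the disc, and we can take it to be the Borel embedding. This proves (K1).

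On every factor which acts nontrivially, $\theta$ and the conjugation defining $L_\R$ both commute with $\Gamma$. They agree, by the Borel density theorem. So $L_\R$ preserves the Hermitian form on $A$. If $\ell\in L_\R$ lifts $\gamma\in\Gamma$, then $u:=\ell^{-1}\gamma$ commutes with $L$ on $A$. It preserves the Hermitian form and the subspace $\fn_sA=F_s$, so it lies in the compact group $\operatorname{U}(F_s)\times\operatorname{U}(F_s^\perp)$. This proves (K2).
\end{proof}

\begin{Proposition}\label{prop:structure}
There is a Kuga structure whose developing map pulls back the Lie algebra of $J$ to $\fj$.
\end{Proposition}

\begin{proof}
Use the section $\varphi_0$ of \eqref{eq:flat} to identify $\tM$ with $\delta^*\VV$. An element of $\fj$, and the linear vector field on $\delta^*\VV$ defined by its image in $\fl$, have the same projection to $D$ and the same brackets with $A$. So they differ by a translation field. Hence $\ft$ is an $\fl$-invariant space of sections of $\delta^*\VV$, and $\ft=A$ by Lemma~\ref{lem:BW}. Pick a Levi decomposition $\fj=\fl\ltimes A$. We look for a section of $\tM\to D$ tangent to $\fl$.

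Fix $s\in D$, and write $\fp$, $\fn$ for $\fp_{\delta(s)}$, $\fn_{\delta(s)}$. The algebra $\fp$ acts by affine vector fields on $\tM_s$. This affine space is the product of its quotients modelled on $A_+/\fn A_+$ and on $A_0$. On the first, a grading element $e$ has linear part with negative eigenvalues, so it has a unique zero. The centralizer of $e$ vanishes there. So does any $\nu\in\fn$, since $[e,\nu]=\nu$ and $1$ is not an eigenvalue. On the second quotient, $\fp$ acts by translations, through a Lie algebra morphism $\chi_s\colon\fp\to A_0$. We claim that $\chi_s=0$.

Let $y\colon\tM\to A_0$ be the $A_0$-component of our identification with $\delta^*\VV$. By \eqref{eq:flat}, $dy$ is $\Pi$-equivariant. For $\xi\in[\fj,\fj]=\fl\ltimes A_+$, the function $dy(\xi)$ is constant on fibers, and vanishes when $\xi\in A_+$. We get a holomorphic bundle map $\bm\fl\to\bm A_0$ on $S$, whose restriction to the isotropy subbundle is $\chi$. The characters of $\fp$ are spanned by its traces $\tr_i$ on the summands $T_i$. So $\chi=\sum\tr_i\otimes u_i$, for holomorphic sections $u_i$ of the unitary flat bundle $\bm A_0$. These sections are parallel.

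Push out the extension $0\to\bm\fp\to\bm\fl\to TS\to0$ along $\tr_i$. Up to sign, the result is the Atiyah extension of $\det T_i$. Its class is represented by a nonzero multiple $\omega_i$ of the K\"ahler form of $D_i$. The push out along $\chi$ splits, because $\chi$ extends to $\bm\fl$. So $\sum\omega_i\otimes u_i$ is $\bar\partial$-exact. It is also parallel, hence harmonic, so it is zero. Thus every $u_i$ vanishes, which proves the claim.

So $\fp$ vanishes at some point of $\tM_s$. The $\fl$-orbit of that point maps to $D$ by a local biholomorphism. Paths lift, because the fields are affine on the fibers. So the orbit covers $D$, and is the graph of a section $\varphi$. For $\gamma\in\Pi$, the section $\gamma\varphi$ is tangent to another Levi subalgebra, which is conjugate to $\fl$ by translation by an element of $A$. Two sections tangent to $\fl$ differ by an element of $A$, by Lemma~\ref{lem:BW}. So $\gamma\varphi-\varphi\in A$, and $(\delta,\varphi)$ is a Kuga structure. With $\varphi$ as zero section, $\fl$ acts by the linear vector fields, so $\fj$ is the pullback of the Lie algebra of $J$.
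\end{proof}

\section{Factoring the developing map}\label{sec:factor}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:fibration}, \ref{prop:base} and~\ref{prop:kuga}, a finite unramified covering of $M$ is a Kuga family. Proposition~\ref{prop:moduli} describes its Kuga structures. Now take any Kuga family $M$, and any $(X,G)$-structure on it, with transitive algebra $\fg$. Proposition~\ref{prop:structure} gives a Kuga structure $\dev_0$ whose algebra $\fj$ normalizes $\fg$.

\emph{Existence of $\iota$.} Use $\dev_0$ to move $\fg$ from a small open subset of $\tM$ to $Y$. By Lemma~\ref{lem:extend}(2), it extends to a $J$-invariant Lie algebra of vector fields on $Y$. This algebra is transitive, since $J$ is. Let $\fg$ act diagonally on $Y\times X$, and take its orbit through a point $(\dev_0(x),\dev(x))$. The two isotropy algebras agree, so the orbit projects by local biholomorphisms to $Y$ and to $X$. Any smooth path in $Y$ is a trajectory of a time dependent element of $\fg$, and such fields are complete on $X$. So the orbit covers the simply connected manifold $Y$. It is therefore the graph of a local biholomorphism $\iota$, and $\dev=\iota\circ\dev_0$ by analytic continuation.

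\emph{Uniqueness.} Suppose that $\dev$ factors in this way through Kuga structures $(\delta,\varphi)$ and $(\delta',\varphi')$. Both of their algebras lie in the finite-dimensional algebra $\widehat\fg$. On an idle disc, they project to two copies of $\mathfrak{sl}_2$ generating a finite-dimensional algebra of vector fields. By Lie's classification, such an algebra on a curve has dimension at most three. So the copies coincide, and we can assume that $\delta=\delta'$. The translation fields in $\widehat\fg$ form an $\fl$-invariant space, which is $A$ by Lemma~\ref{lem:BW}. Let $\psi:=\varphi'-\varphi$. The two lifts to $\tM$ of any $\xi\in\fl$ differ, up to sign, by the translation field $\xi\cdot\psi$, which therefore lies in $A$. So $A+\C\psi$ is $\fl$-invariant, and $\psi\in A$.

\emph{Algebraic models.} Here $\fj\subseteq\fe\subseteq\fg$. As $J$ is simply connected, $\iota$ is equivariant for a morphism $J\to G$. Also $\iota\circ\rho_0(\gamma)=\rho(\gamma)\circ\iota$ for $\gamma\in\Pi$, on the image of $\dev_0$ and hence on $Y$. So for every $j\in J_M$, some $g\in G$ satisfies $\iota\circ j=g\circ\iota$. It is unique since $G$ acts faithfully, and $j\mapsto g$ is a group morphism. Conversely, any Kuga structure composed with any equivariant $\iota$ is an $(X,G)$-structure. Changing $\dev_0$ by an element of $J$ changes the composition by an element of $G$. Together with uniqueness, this gives the bijection.
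\end{proof}

\begin{Corollary}\label{cor:uniformize}
Take a Kuga family $M$ in which no idle disc has a nonzero $\Gamma$-invariant quadratic differential, and an $(X,G)$-structure on $M$ with algebraic model. Then the developing map is a covering map onto an open orbit $\Omega\subseteq X$ of the real Lie group $L_\R\ltimes A$. If $A_0=0$, then $\iota$ embeds $Y$ in $X$, and $M=\rho(\Pi)\backslash\Omega$.
\end{Corollary}

\begin{proof}
The map $\dev_0$ identifies $\tM$ with $Y|_D$, an orbit of $L_\R\ltimes A$. An equivariant local diffeomorphism from one homogeneous space onto another is a covering map. If $\iota(y)=\iota(y')$, then $y$ and $y'$ have the same isotropy algebra in $\fj$. We can assume that $y$ lies in the zero section, over a point $s$. Then $y'$ is a vector in $\VV_s$ killed by $\fp_s$, so lies in $A_0$.
\end{proof}

\section{Which subvarieties develop}\label{sec:develop}

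We finish with the question studied in \cite{BM24}. A map $Z\to M$ from an irreducible normal compact complex space \emph{virtually develops} if the holonomy has finite image on $\pi_1(Z)$. A finite unramified covering of $Z$ then maps to $X$, identifying the pullbacks of $TM$ and $TX$. In this section, $G$ need not act faithfully.

\begin{Theorem}\label{thm:develop}
Take an $(X,G)$-structure on a Kuga family $M\to S$. After a finite unramified covering of $S$, there is a complex torus $T$, acting freely on $M$ by translations of the fibers, so that a map $Z\to M$ virtually develops just when its image lies in a $T$-orbit. If the model is algebraic, $T$ is a point.
\end{Theorem}

\begin{proof}
Let $\Lambda_0\subseteq\Lambda$ consist of the elements whose holonomy has finite order. It is saturated and $\Pi$-invariant. Its span $B\subseteq A$ is therefore invariant under $\fd$, and so under $\fl$. Each element of $\Lambda_0$ acts on $\fg$ by an operator whose exponential has finite order. So $B$ acts on $\fg$ by commuting semisimple operators. On the other hand, $\fl B\subseteq[\fj,A]$ acts nilpotently on every finite-dimensional $\fj$-module. So $\fl B$ commutes with $\fg$. A nonzero vector field commuting with a transitive algebra has no zeros, while the elements of $\fn_sB$ vanish on $\tM_s$. Hence $\fn_sB=0$, i.e., $B\subseteq A_0$.

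The group $\Gamma$ acts unitarily on $A_0$, preserving the discrete subgroup $\Lambda_0$. After a finite covering, it fixes $\Lambda_0$ pointwise. Let $T$ be the largest compact complex subtorus of $A_0/\Lambda_0$. It acts freely on $M$ by translations, and any map into one of its orbits virtually develops.

Conversely, suppose that $Z\to M$ virtually develops. Since $-K_X$ is spanned by global sections, so is the pullback of $-K_M$ to a finite covering of $Z$. By \eqref{eq:canonical}, $Z$ maps into a fiber. Take the smallest subtorus having a translate which contains the image of $Z$. The image of $\pi_1(Z)$ has finite index in the lattice of that subtorus. So that lattice lies in $\Lambda_0$, and the subtorus lies in $T$.

If the model is algebraic, a finite covering of a $T$-orbit immerses in an orbit of a commutative linear algebraic group, by Lemma~\ref{lem:algebraic}. Such an orbit is affine, so $T$ is a point.
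\end{proof}

With Section~\ref{subsec:rational}, this extends to Fujiki manifolds, and to all models, the fibrations by flag varieties and tori of \cite[Theorem~1.1]{BM24}, together with the description of developing subvarieties. The conjecture at the end of \cite{BM24} also asks for a holomorphic section over $S$, and that clause has to be dropped. A generic flat principal elliptic bundle over a curve of genus at least two is a Kuga family of algebraic dimension one, so neither it nor any finite unramified covering has a section.

Our methods leave open the corresponding question without flatness.

\begin{Conjecture}
Every Fujiki manifold which contains no rational curves and bears a holomorphic Cartan geometry has a finite unramified covering by a Kuga family.
\end{Conjecture}

\begin{thebibliography}{99}

\bibitem{BD} I.~Biswas and S.~Dumitrescu, Holomorphic Cartan geometries on complex tori, \emph{C. R. Math. Acad. Sci. Paris} \textbf{356} (2018), arXiv:1710.05874.

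\bibitem{BM16} I.~Biswas and B.~McKay, Holomorphic Cartan geometries and rational curves, \emph{Complex Manifolds} \textbf{3} (2016), arXiv:1005.1472.

\bibitem{BM24} I.~Biswas and B.~McKay, Locally homogeneous holomorphic geometric structures on projective varieties, \emph{SIGMA} \textbf{20} (2024), 030, arXiv:2302.13649.

\bibitem{Blanchard} A.~Blanchard, Sur les vari\'et\'es analytiques complexes, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{73} (1956), 157--202.

\bibitem{Bourbaki} N.~Bourbaki, \emph{Lie groups and Lie algebras, Chapters 7--9}, Springer, 2005.

\bibitem{CCE} F.~Campana, B.~Claudon and P.~Eyssidieux, Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire, \emph{Compos. Math.} \textbf{151} (2015), arXiv:1302.5016.

\bibitem{Corlette} K.~Corlette, Flat $G$-bundles with canonical metrics, \emph{J. Differential Geom.} \textbf{28} (1988), 361--382.

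\bibitem{Deligne} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{Demailly} J.-P.~Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} \textbf{1} (1992), 361--409.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, Compact complex manifolds with numerically effective tangent bundles, \emph{J. Algebraic Geom.} \textbf{3} (1994), 295--345.

\bibitem{DM} S.~Dumitrescu and B.~McKay, Symmetries of holomorphic geometric structures on tori, \emph{Complex Manifolds} \textbf{3} (2016), arXiv:1509.01145.

\bibitem{JR15} P.~Jahnke and I.~Radloff, Projective uniformization, extremal Chern classes and quaternionic Shimura curves, \emph{Math. Ann.} \textbf{363} (2015), arXiv:1404.2848.

\bibitem{JRquadric} P.~Jahnke and I.~Radloff, Projective manifolds modeled after hyperquadrics, arXiv:1502.07843.

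\bibitem{Kawamata} Y.~Kawamata, On the length of an extremal rational curve, \emph{Invent. Math.} \textbf{105} (1991), 609--611.

\bibitem{Klingler98} B.~Klingler, Structures affines et projectives sur les surfaces complexes, \emph{Ann. Inst. Fourier} \textbf{48} (1998), 441--477.

\bibitem{Klingler01} B.~Klingler, Un th\'eor\`eme de rigidit\'e non-m\'etrique pour les vari\'et\'es localement sym\'etriques hermitiennes, \emph{Comment. Math. Helv.} \textbf{76} (2001), 200--217.

\bibitem{Kobayashi} S.~Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{KO80} S.~Kobayashi and T.~Ochiai, Holomorphic projective structures on compact complex surfaces, \emph{Math. Ann.} \textbf{249} (1980), 75--94.

\bibitem{KO81} S.~Kobayashi and T.~Ochiai, Holomorphic structures modeled after compact Hermitian symmetric spaces, in \emph{Manifolds and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981.

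\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{McKayKE} B.~McKay, Holomorphic geometric structures on K\"ahler--Einstein manifolds, \emph{Manuscripta Math.} \textbf{153} (2017), arXiv:1308.1613.

\bibitem{McKayParabolic} B.~McKay, Holomorphic parabolic geometries on smooth projective varieties, arXiv:2507.15691.

\bibitem{MokYeung} N.~Mok and S.-K.~Yeung, Geometric realizations of uniformization of conjugates of Hermitian locally symmetric manifolds, in \emph{Complex analysis and geometry}, Plenum, 1993, 253--270.

\bibitem{Ochiai} T.~Ochiai, Geometry associated with semisimple flat homogeneous spaces, \emph{Trans. Amer. Math. Soc.} \textbf{152} (1970), 159--193.

\bibitem{Sampson} J.~H.~Sampson, Applications of harmonic maps to K\"ahler geometry, \emph{Contemp. Math.} \textbf{49} (1986), 125--134.

\bibitem{Satake} I.~Satake, \emph{Algebraic structures of symmetric domains}, Iwanami Shoten and Princeton University Press, 1980.

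\bibitem{VP} D.~Villalobos-Paz, Moishezon spaces and projectivity criteria, arXiv:2105.14630.

\end{thebibliography}

\end{document}
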